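\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\LCS}{\operatorname{LCS}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Trivial}{\mathsf{Trivial}}
\newcommand{\DP}{\mathsf{DP}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\rev}[1]{\overleftarrow{#1}}

\title{Approximating binary longest common subsequence\\ within $2-\sqrt2-\eps$ in deterministic linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Counting zeros and ones approximates the Longest Common Subsequence (LCS) of two binary strings within a factor $\frac12$. Rubinstein and Song, and then He and Li, improved this by a tiny constant in time $n^{1+\eps}$, using approximation algorithms for edit distance as a subroutine. We give a deterministic linear-time algorithm with ratio $2-\sqrt2-\eps$, where $2-\sqrt2\approx0.586$, for every fixed $\eps>0$ and for strings of arbitrary lengths. He and Li singled out this constant as the apparent limit of methods based on deletion codes.

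The algorithm also runs in three passes and polylogarithmic space. Consequently, $2-\sqrt2$ is the exact threshold for deterministic approximation of binary LCS in communication and streaming: every smaller ratio costs polylogarithmically many bits, and every larger ratio costs linearly many.

Our main tool splits the length of a string, at each scale, into a ``signal'' and a ``noise,'' neither of which can decrease when letters are inserted. Common subsequences appear as level sets of the signal of hybrid strings, formed from a prefix of one input and a suffix of the other.
\end{abstract}

\section{Introduction}

We study how well the Longest Common Subsequence (LCS) of two binary strings can be approximated in the time it takes to read them. Dynamic programming computes the LCS of strings of length at most $n$ in time $O(n^2)$. No truly subquadratic exact algorithm is known, and one would speed up satisfiability algorithms for expressive classes of formulas \cite{BK15,AHWW16}.

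The longer of the best all-zeros and all-ones common subsequences is a $\frac12$-approximation. Improving on it turned out to be difficult. Rubinstein and Song \cite{RS20} obtained ratio $\frac12+\delta$ for strings of equal length. He and Li \cite{HL23} handled arbitrary lengths in time $n^{1+\eps}$, with a very small $\delta$ depending on $\eps$. Both reductions are deterministic, but both ultimately call a constant-factor approximation of edit distance, such as \cite{CDGKS20,AN20}. The known truly subquadratic algorithms for that task are randomized, and finding a deterministic one is listed as open in \cite{Gor26}.

Randomized algorithms have since advanced considerably. Mao and Rubinstein \cite{MR26} gave a $(1-\eps)$-approximation of LCS in time $n^2/2^{\log^{\Omega(1)}n}$, and a recent preprint \cite{OAI26} gives a $(1+\eps)$-approximation of edit distance in time $n^{1+o(1)}$. Both rely on sampling. Deterministic algorithms face additional obstacles, since sufficiently accurate ones imply circuit lower bounds \cite{AB17,AR18,CGLRR19}. For binary LCS, we know of no earlier algorithm with ratio bounded above $\frac12$ that runs in linear time, or that runs in truly subquadratic time without a randomized subroutine.

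The algorithm of He and Li grew out of a bound on deletion codes \cite{GHL22}. They observed that such methods should not be expected to pass the constant
\[
\alpha:=2-\sqrt2=0.5857\ldots,
\]
because of the following construction.

\begin{theorem}[Bukh, Guruswami and H{\aa}stad \cite{BGH17}]\label{thm:bgh}
For every $\eps>0$ there is $c>0$ such that, for infinitely many $n$, some set of at least $2^{cn}$ binary strings of length $n$ has $\LCS(x,x')<(\alpha+\eps)n$ for all distinct members $x,x'$.
\end{theorem}

This left open nearly the whole interval between $\frac12$ and $\alpha$.

\begin{question}\label{q:main}
Can a fast deterministic algorithm approximate binary LCS with ratio close to $2-\sqrt2$?
\end{question}

We show that linear time suffices.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a deterministic algorithm that, given binary strings $x,y$ of lengths at most $n$, outputs a $(2-\sqrt2-\eps)$-approximation of $\LCS(x,y)$ in time $O_\eps(n)$. A common subsequence of the reported length can be found in time $O_\eps(n\log n)$.
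\end{theorem}

More precisely, the first time bound is $O(n/\eps^2)+(\log n)^{O_\eps(1)}$. The algorithm does not use edit distance. It summarizes the strings separately and then compares the summaries. Among deterministic algorithms of this kind its ratio is optimal, unconditionally.

\begin{theorem}\label{thm:threshold}
Fix $\eps>0$, and consider binary strings $x,y$ of lengths at most $n$.
\begin{enumerate}
\item A $(2-\sqrt2-\eps)$-approximation of $\LCS(x,y)$ can be computed deterministically in three passes over the input with $(\log n)^{O_\eps(1)}$ bits of memory. Hence two players holding $x$ and $y$ can compute it deterministically with $(\log n)^{O_\eps(1)}$ bits of communication.
\item For infinitely many $n$, every deterministic protocol for a $(2-\sqrt2+\eps)$-approximation communicates $\Omega_\eps(n)$ bits. Hence every deterministic $p$-pass streaming algorithm with this ratio uses $\Omega_\eps(n/p)$ bits of memory.
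\end{enumerate}
\end{theorem}

Item 2 is the standard fooling-set argument applied to Theorem~\ref{thm:bgh}. Our contribution is the matching upper bound. The optimality concerns communication and space; we do not prove a time lower bound for larger ratios.

We retain the outer framework of \cite{HL23}: find a small family of properties that are inherited by supersequences, use them to certify pairs of substrings, and combine the certificates by dynamic programming. The properties and the argument that certifies a pair are different. They work even when the two substrings have the same length, which is where \cite{HL23} needs edit distance. We also use an entropy-increment argument to find a scale at which a string is homogeneous. Regularity arguments of this kind for strings appear in \cite{APP13,FKT14,GHL22}.

For an alphabet of size $q$, the trivial ratio is $\frac1q$. Akmal and Vassilevska Williams \cite{AW21}, combined with \cite{HL23}, improved this by a small constant. Theorem~\ref{thm:main} improves it by a factor of $1.17$ for every $q$.

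\begin{corollary}\label{cor:q}
For all $q\ge2$ and $\eps>0$, the LCS of two $q$-ary strings of lengths at most $n$ has a deterministic $\frac{4-2\sqrt2-\eps}{q}$-approximation in time $O_{q,\eps}(n)$.
\end{corollary}

\section{Preliminaries}

\paragraph{Strings}
Strings are binary unless stated otherwise. We write $0(u)$ and $1(u)$ for the numbers of zeros and ones in $u$, and $\rev u$ for its reversal. A \emph{run} is a maximal constant substring. A property of strings is \emph{hereditary} if it is preserved by inserting letters.

\paragraph{Intervals}
We write $u_{(a,b]}=u_{a+1}\cdots u_b$. The prefixes $u_{\le s},u_{<s}$ and suffixes $u_{\ge s},u_{>s}$ have their obvious meanings.

\paragraph{Algorithms}
We use a word RAM with logarithmic word size. A $\rho$-approximation is a number between $\rho\LCS(x,y)$ and $\LCS(x,y)$. Put
\[
\Trivial(x,y)=\max\big(\min(0(x),0(y)),\ \min(1(x),1(y))\big).
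\]
Then $\Trivial(x,y)\le\LCS(x,y)\le2\,\Trivial(x,y)$. The \emph{$r$-stretch} of a string replaces each letter by $r$ copies of itself.

\begin{lemma}\label{lem:stretch}
A common subsequence of length $V$ of the $r$-stretches of $x$ and $y$ yields, in linear time, a common subsequence of $x$ and $y$ of length $\lceil V/r\rceil$.
\end{lemma}
\begin{proof}
Keep the letters numbered $1,r+1,2r+1,\dots$. In each stretched string their positions are at least $r$ apart, so they come from distinct original letters.
\end{proof}

\section{Proof sketch}

The trivial algorithm writes the length of a string as the sum of two quantities, $0(u)$ and $1(u)$, that can only grow under insertions. We use a family of further decompositions
\[
|u|=S_h(u)+N_h(u),\qquad h=1,2,\dots.
\]
The \emph{noise} $N_h(u)$ is the cost of the best piecewise constant approximation of $u$, where a wrong letter costs $1$ and a change of value costs $h$. The \emph{signal} $S_h(u)$ is the rest of the length. Both can only grow under insertions.

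\paragraph{Matching.}
Suppose $u_s=v_t$. Glue the prefix of $u$ ending at $s$ to the suffix of $v$ starting at $t$, identifying the two equal letters. The signal of this hybrid is the \emph{level} of the match $(s,t)$. The match is \emph{good} if doubling the shared letter raises the signal. By monotonicity, the good matches at any one level form a common subsequence. So we only need to count the good matches and divide by the number of levels.

Consider homogeneous balanced strings in which the noise is a fraction $\theta$ of the length. Half of all pairs $(s,t)$ are matches, and we show that at most a fraction $\theta^2$ of all pairs are matches that fail to be good. Levels change at rate $1-\theta$. Some level therefore gives a common subsequence of relative length about
\[
\frac{1/2-\theta^2}{1-\theta}.
\]
This is largest at $\theta=1-1/\sqrt2$, where it equals $2-\sqrt2$.

\paragraph{Covering.}
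Let $z$ be an unknown longest common subsequence of $x$ and $y$. We cut $z$ into polylogarithmically many blocks, most of them homogeneous. In each block, we increase $h$ until the noise fraction reaches $1-1/\sqrt2$. If it never does, the block contains a long subsequence with few runs, which counting letters can certify. Otherwise, we record lower bounds on the numbers of zeros and ones, the noise and the signal in each of its parts. The corresponding substrings of $x$ and $y$ inherit these bounds, however long they are. We show that the inherited bounds are enough for the matching argument. A dynamic program of polylogarithmic size then finds the best sequence of such certificates.

\section{Algorithmic structure lemma}

\subsection{Statement}

The algorithm uses this section only through the following lemma.

\begin{lemma}[Algorithmic structure lemma]\label{lem:struct}
For every integer $r\ge200$ there is $M_0$ such that the following holds for all integers $M\ge M_0$. There are an explicit positive integer $\tau$ and an explicit family $\cQ$ of hereditary properties, where each $Q\in\cQ$ has a value $\val(Q)\in\{0,\tau,2\tau,\dots\}$, such that:
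\begin{enumerate}
\item \textup{(Size.)} Both $M/\tau$ and $|\cQ|$ are at most $(\log M)^{O_r(1)}$.
\item \textup{(Matching.)} If $u$ and $v$ both have $Q$, then they have a common subsequence of length $\val(Q)$. It can be found in time $O(\ell\log\ell)$, where $\ell=|u|+|v|$.
\item \textup{(Covering.)} Suppose $M\le|z|\le2M$ and every run of $z$ has length at least $r$. Then $z$ is a concatenation of nonempty blocks $z^1,\dots,z^P$ with properties $Q_1,\dots,Q_P\in\cQ$ such that
\[
\sum_{i}\val(Q_i)\ge\Big(\alpha-\frac{13}{r}\Big)|z|,
\]
and $z^i$ still has $Q_i$ after any set of at most $3\tau$ of its letters is deleted.
\item \textup{(Testing.)} A string of length $\ell$ can be preprocessed in time $O(r\ell)$ so that any $Q\in\cQ$ can be tested on any substring in time $O(r^2\log^2\ell)$. Also, the shortest prefix having $Q$ can be recognized as soon as it has been read, using $O_r(\log(\ell+M))$ bits.
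\end{enumerate}
\end{lemma}

Throughout this section we fix $r\ge200$ and put
\[
\eta=1/r,\qquad k=r^2,\qquad \theta=1-1/\sqrt2.
\]

\subsection{Signal and noise}

\begin{definition}
Let $h\ge0$ be an integer. A \emph{labeling} of $u$ is a binary string $\lambda$ with $|\lambda|=|u|$. Its cost is
\[
\#\{i:\lambda_i\ne u_i\}+h\cdot\#\{i:\lambda_i\ne\lambda_{i+1}\}.
\]
The \emph{noise} $N_h(u)$ is the least cost of a labeling, and the \emph{signal} is $S_h(u)=|u|-N_h(u)$.
\end{definition}

This cost is the usual objective of total-variation denoising, specialized to binary sequences.

\begin{lemma}\label{lem:basic}
For all strings $u,v$:
\begin{enumerate}
\item[(a)] Inserting a letter raises one of $N_h(u),S_h(u)$ by $1$ and leaves the other unchanged.
\item[(b)] $N_h(u)+N_h(v)\le N_h(uv)\le N_h(u)+N_h(v)+h$.
\item[(c)] $N_h(u)\le\min(0(u),1(u))$. In particular, $N_h(u)\le S_h(u)$.
\item[(d)] $N_h(u)\le N_{h'}(u)\le\frac{h'}{h}N_h(u)$ for $1\le h\le h'$, and $N_1(u)\le\#\{i:u_i\ne u_{i+1}\}$.
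\end{enumerate}
\end{lemma}
\begin{proof}
Deleting a letter together with its label does not raise the cost. An inserted letter can copy a neighboring label, at extra cost at most $1$. This gives (a). For (b), restrict or concatenate optimal labelings. For (c), use the constant labelings. For (d), compare the costs of a fixed labeling under $h$ and $h'$, and use $\lambda=u$ for the last bound.
\end{proof}

The noise is computed by a walk on $\{-h,\dots,h\}$. The walk starts at $0$ and reads $u$ from left to right. A one moves it up by $1$ and a zero moves it down by $1$, unless the step would leave the range. In that case the walk stays where it is and the letter is called \emph{stuck}. The other letters are \emph{moving}. The \emph{height} of a moving letter is the midpoint of its step, which is one of $2h$ half-integers. Let $K_c(u)$ be the number of moving letters equal to $c$. The walk ends at $K_1(u)-K_0(u)$.

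\begin{lemma}\label{lem:walk}
For all strings $u,v$,
\[
N_h(uv)=\min_{c\in\{0,1\}}\big(K_c(u)+K_c(\rev v)\big).
\]
In particular, $N_h(u)=\min(K_0(u),K_1(u))$, and $N_h(u)\le K_c(u)\le N_h(u)+h$ for both $c$.
\end{lemma}
\begin{proof}
Write $\bar c=1-c$. Let $E_c(u)$ be the least cost of a labeling of $u$ followed by a virtual label $c$, which has no letter but counts for changes of label. We show by induction that $E_c(u)=K_{\bar c}(u)$. Both sides vanish on the empty string. The induction hypothesis gives $|E_0(u)-E_1(u)|\le h$. Considering the two labels for an appended letter $c$, we get
\begin{align*}
E_c(uc)&=\min\big(E_c(u),\ E_{\bar c}(u)+1+h\big)=E_c(u),\\
E_{\bar c}(uc)&=\min\big(E_{\bar c}(u)+1,\ E_c(u)+h\big).
\end{align*}
Thus $E_{\bar c}$ is unchanged if $K_c(u)-K_{\bar c}(u)=h$, that is, if the letter is stuck. Otherwise it rises by $1$. This completes the induction.

A virtual label placed between $u$ and $v$ cannot lower the cost of a labeling, and it is free if it copies a neighbor. So $N_h(uv)=\min_c(E_c(u)+E_c(\rev v))$.
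\end{proof}

\subsection{The matching lemma}

\begin{definition}
A \emph{pattern} is a triple $(n_0,n_1,h)$ of positive integers such that its \emph{length} $m=n_0+n_1$ satisfies $\min(n_0,n_1)\ge m/3$ and $h\le m/(4k)$. Put $\nu=\lfloor\theta m\rfloor$ and $\sigma=m-\nu=\lceil m/\sqrt2\rceil$. A string $u$ \emph{fits} the pattern if
\[
0(u)\ge n_0,\qquad 1(u)\ge n_1,\qquad N_h(u)\ge\nu,\qquad S_h(u)\ge\sigma.
\]
\end{definition}

Fitting a pattern is hereditary, by Lemma~\ref{lem:basic}(a).

\begin{lemma}[Matching lemma]\label{lem:match}
Fix a pattern of length $m$. If each of $u$ and $v$ is a concatenation of $k$ strings that fit it, then $\LCS(u,v)\ge(\alpha-3\eta)km$. Such a common subsequence can be found in time $O(\ell\log\ell)$, where $\ell=|u|+|v|$.
\end{lemma}

We need three ingredients. The first makes the signal exact.

\begin{lemma}\label{lem:trim}
If $u$ fits $(n_0,n_1,h)$, then in time $O(|u|\log|u|)$ we can find a subsequence $u'$ with $0(u')\ge n_0$, $1(u')\ge n_1$ and $S_h(u')=\sigma$.
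\end{lemma}
\begin{proof}
Take the shortest prefix of $u$ with noise $\nu$, and select its moving letters. On this subsequence the walk makes the same moves. By Lemma~\ref{lem:walk}, the subsequence has noise $\nu$ and at most $\nu+h\le m/3$ copies of each letter.

Select further letters of $u$ until there are exactly $n_0$ zeros and $n_1$ ones. The noise is now at least $\nu$, so the signal is at most $\sigma$. Finally, add the remaining letters from left to right. The signal rises in steps of at most $1$ and ends at $S_h(u)\ge\sigma$, so at some point it equals $\sigma$. Binary search finds this point.
\end{proof}

Fix strings $u,v$ and the integer $h$. A \emph{match} is a pair $(s,t)$ with $u_s=v_t$. For a match, $u_{\le s}v_{>t}$ and $u_{<s}v_{\ge t}$ are the same string, and its signal is the \emph{level} of the match. The match is \emph{good} if $S_h(u_{\le s}v_{\ge t})$ exceeds its level, and \emph{bad} otherwise.

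\begin{lemma}\label{lem:chain}
The good matches at any one level are strictly increasing in both coordinates. They therefore form a common subsequence of $u$ and $v$.
\end{lemma}
\begin{proof}
Let $(s,t)\ne(s',t')$ be good matches with $s\le s'$ and $t\ge t'$. If $s<s'$, then $u_{\le s}v_{\ge t}$ is a subsequence of $u_{<s'}v_{\ge t'}$. If $t>t'$, it is a subsequence of $u_{\le s'}v_{>t'}$. In both cases the level of $(s',t')$ is at least $S_h(u_{\le s}v_{\ge t})$, which exceeds the level of $(s,t)$.
\end{proof}

To identify the bad matches, run the walk forward on $u$ and \emph{backward} on $v$. This determines the moving letters of both strings and their heights.

\begin{lemma}\label{lem:bad}
A match of two ones is bad exactly when both are moving and their heights have negative sum. A match of two zeros is bad exactly when both are moving and their heights have positive sum.
\end{lemma}
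\begin{proof}
A match $(s,t)$ is bad exactly when inserting $v_t$ into $u_{\le s}v_{>t}$ raises the noise. By Lemma~\ref{lem:walk}, the noise before the insertion is $\min(F_0,F_1)$, where $F_c=K_c(u_{\le s})+K_c(\rev{v_{>t}})$. If $v_t$ is stuck, neither term changes, and the match is good. Symmetrically, the match is good if $u_s$ is stuck.

Suppose both letters are moving and equal $c$. The insertion raises only $F_c$, so the match is bad exactly when $F_c<F_{1-c}$. Now $F_1-F_0$ is the position of the forward walk just after $u_s$, plus the position of the backward walk just before $v_t$. The two steps have the same direction, so this is the sum of their midpoints.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
Apply Lemma~\ref{lem:trim} to every part. We may then assume that $u=u^1\cdots u^k$ and $v=v^1\cdots v^k$, where each part has signal exactly $\sigma$, at least $n_0$ zeros and at least $n_1$ ones. Levels, heights and good matches refer to the whole strings $u$ and $v$.

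\paragraph{Counting good matches.}
Fix parts $u^i$ and $v^j$, and write $N=N_h(u^i)$ and $N'=N_h(v^j)$. By Lemmas~\ref{lem:walk} and~\ref{lem:basic}(b), the number of moving ones in $u^i$ is
\[
K_1(u^1\cdots u^i)-K_1(u^1\cdots u^{i-1})\le N_h(u^1\cdots u^i)+h-N_h(u^1\cdots u^{i-1})\le N+2h.
\]
For a height $p$, let $a_p$ be the larger of the number of moving ones and the number of moving zeros of height $p$ in $u^i$. Crossings of a given height alternate in direction, so these two numbers differ by at most $1$. Hence $\sum_pa_p\le N+4h$. Define $b_{p}$ in the same way for $v^j$, so that $\sum_pb_p\le N'+4h$. By Lemma~\ref{lem:bad}, the number of bad matches between $u^i$ and $v^j$ is at most
\[
\sum_{p+p'<0}a_pb_{p'}+\sum_{p+p'>0}a_pb_{p'}\le(N+4h)(N'+4h)\le NN'+12h\sigma.
\]
The last step uses $N,N',4h\le\sigma$.

Put $e_0=0(u^i)-N$ and $e_1=1(u^i)-N$, and define $e'_0,e'_1$ likewise for $v^j$. These numbers are nonnegative, and $\sigma=N+e_0+e_1=N'+e'_0+e'_1$. The number of matches between the two parts is
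\[
(N+e_0)(N'+e_0')+(N+e_1)(N'+e_1')=NN'+\sigma^2-e_0e_1'-e_1e_0'.
\]
We have $e_0=\sigma-1(u^i)\le\sigma-n_1$ and $e_1\le\sigma-n_0$, and the same bounds hold for $e_0',e_1'$. Thus
\[
e_0e_1'+e_1e_0'\le2(\sigma-n_0)(\sigma-n_1)\le\tfrac12(2\sigma-m)^2.
\]
Since $m/\sqrt2\le\sigma\le m/\sqrt2+1$, the number of good matches between $u^i$ and $v^j$ is at least
\begin{equation}\label{eq:good}
\sigma\Big(2m-\sigma-\frac{m^2}{2\sigma}-12h\Big)\ge\sigma(\alpha m-1-12h)\ge(\alpha-\eta)m\sigma.
\end{equation}

\paragraph{Counting levels.}
By Lemma~\ref{lem:basic}(b), a concatenation of $d\le2k$ parts has signal between $d\sigma-2kh$ and $d\sigma$. For a match between $u^i$ and $v^j$, the string $u_{\le s}v_{>t}$ contains a concatenation of $k+i-j-1$ parts, and it is contained in a concatenation of $k+i-j+1$ parts. So if $0\le i-j<r$, its level lies in the interval
\[
\Lambda=\big[(k-1)\sigma-2kh,\ (k+r)\sigma\big].
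\]
As $2kh+1\le m/2+1\le\sigma$, this interval contains at most $(r+2)\sigma$ integers. There are at least $r(k-r)=(1-\eta)rk$ pairs $(i,j)$ with $0\le i-j<r$. By \eqref{eq:good}, the average number of good matches per level in $\Lambda$ is at least
\[
\frac{(1-\eta)rk\,(\alpha-\eta)m}{r+2}\ge(1-3\eta)(\alpha-\eta)km\ge(\alpha-3\eta)km.
\]
Lemma~\ref{lem:chain} now gives the bound on $\LCS(u,v)$.

\paragraph{Finding a level.}
Let $\Phi(s,t)=S_h(u_{\le s}v_{>t})$. Once both walks and their counts are stored, Lemma~\ref{lem:walk} evaluates $\Phi$ in constant time. The function $\Phi$ is nondecreasing in $s$ and nonincreasing in $t$. For a given $L$, the indices $t\ge1$ with $\Phi(s,t)\le L$ therefore form a suffix of $v$, and its starting point $t_s$ is nondecreasing in $s$.

We count the good matches of level at most $L$ in one sweep over $s$. Let $p_s$ be the position of the forward walk after $u_s$. For the current suffix, maintain the letter counts and the number of moving letters of each value and height. Also maintain the number of moving ones of height below $-p_s$ and the number of moving zeros of height above $-p_s$. By Lemma~\ref{lem:bad}, these last two numbers count the bad partners of $u_s$ when it is a moving one or a moving zero, respectively. Each step changes $p_s$ by at most $1$, and each letter leaves the suffix at most once. The sweep thus takes time $O(\ell)$.

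Now bisect $\Lambda$ repeatedly, keeping the part with the larger average number of good matches per level. After $O(\log\ell)$ sweeps, a single level $L$ remains, and its count is at least the original average. A good match $(s,t)$ at this level has $\Phi(s,t-1)>L=\Phi(s,t)$, so $t=t_s$. One more sweep lists these matches.
\end{proof}

\subsection{Proof of the algorithmic structure lemma}

\begin{proof}[Proof of Lemma~\ref{lem:struct}]
Define $h_1=1$ and $h_{i+1}=\max(h_i+1,\lfloor(1+\eta)h_i\rfloor)$. Then $h_{i+1}\le2h_i$, and $O(r\log(2X))$ terms are at most $X$ for any $X\ge1$. Let $H$ be the set of terms that are at most $M$. Put
\[
Z=2(|H|+1),\qquad T=\lceil r^5\ln Z\rceil,\qquad
w_0=\Big\lfloor\frac{M}{k^{T+1}}\Big\rfloor,\qquad w_j=k^jw_0,\qquad
\tau=\Big\lfloor\frac{\eta w_0}{36k}\Big\rfloor.
\]
Since $k^T=(\log M)^{O_r(1)}$, we can choose $M_0$ so that $w_0\ge72rk$ for all $M\ge M_0$. The family $\cQ$ contains two kinds of properties.
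\begin{itemize}
\item \emph{Count properties.} For each letter $c$ and each multiple $V$ of $\tau$ in $[0,2M]$, take the property of containing at least $V$ copies of $c$. Its value is $V$.
\item \emph{Pattern properties.} Consider each pattern $(n_0,n_1,h)$ such that $h\in H$, $\tau$ divides $n_0$, and the length is $m=\lfloor(1-10\eta)w_j\rfloor$ for some $0\le j<T$. Take the property of being a concatenation of $k$ strings that fit this pattern. Its value is $(\alpha-3\eta)km$, rounded down to a multiple of $\tau$.
\end{itemize}
All these properties are hereditary. Item 1 follows from the choice of parameters. Item 2 is immediate for count properties, and it is Lemma~\ref{lem:match} for pattern properties.

\paragraph{Item 3: choosing a scale.}
Set aside a suffix of $z$ of length less than $w_T\le\eta|z|$, so that the remaining length is a multiple of $w_T$. For $0\le j\le T$, cut what remains into consecutive \emph{$j$-pieces} of length $w_j$. Each $(j+1)$-piece has $k$ $j$-pieces as its \emph{children}.

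To a $0$-piece $u$, attach the distribution $\mu_u$ of an independent pair $(c,\xi)$. Here $c$ is a uniformly random letter of $u$, and $\xi\in H\cup\{\infty\}$ satisfies
\[
\Pr[\xi\le h]=N_h(u)/w_0\qquad\text{for all }h\in H.
\]
This is well defined by Lemma~\ref{lem:basic}(c,d). For a larger piece, let $\mu$ be the average of the distributions of its $0$-pieces.

Let $\mathcal E_j\in[0,\ln Z]$ be the average entropy of the distributions of the $j$-pieces. For some $j<T$ we have $\mathcal E_{j+1}-\mathcal E_j\le\eta^5$. This difference equals the average Kullback--Leibler divergence of the distribution of a $j$-piece from that of its parent. By Pinsker's and Markov's inequalities, at most a fraction $\eta^3$ of the $j$-pieces are at total variation distance more than $\eta$ from their parent.

Call a $(j+1)$-piece \emph{regular} if it has no such child. At most a fraction $k\eta^3=\eta$ of the $(j+1)$-pieces are irregular. Hence the regular pieces cover at least $(1-2\eta)|z|$ letters. The irregular pieces, and the suffix if it is nonempty, become blocks with a count property of value $0$. Since $(1-2\eta)(\alpha-11\eta)\ge\alpha-13\eta$, it remains to obtain value at least $(\alpha-11\eta)|I|$ from each regular piece $I$.

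\paragraph{Item 3: covering a regular piece.}
Write $w=w_j$, so that $|I|=kw$. Let $p$ be the fraction of zeros in $I$, and let $f(h)=\Pr_{\mu_I}[\xi\le h]$. Let $h^*$ be the largest element of $H$ that is at most $w_0/(8k)$. Then $h^*\ge w_0/(16k)$.

Note first that a block with $d$ copies of some letter has a count property of value at least $d-4\tau$ that survives any $3\tau$ deletions.

\emph{Case 1: $p\notin[0.4,0.6]$.} Use $I$ as one block, with a count property for its majority letter. The value is at least $0.6|I|-4\tau\ge\alpha|I|$.

\emph{Case 2: $f(h^*)<\theta$.} Take an optimal labeling of each $0$-piece in $I$ for the parameter $h^*$, and cut the piece wherever the label changes. The labeling costs at most $w_0/2$, so this creates at most $w_0/(2h^*)+1\le9k$ blocks per $0$-piece. At least $(1-\theta)|I|$ letters agree with their labels. Give each block a count property for its label. The loss is at most $9k\cdot4\tau\le\eta w_0$ per $0$-piece, so the total value is at least $(1-\theta-\eta)|I|\ge\alpha|I|$.

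\emph{Case 3: $p\in[0.4,0.6]$ and $f(h^*)\ge\theta$.} The runs of $z$ have length at least $r$, so every $0$-piece $u$ has $N_1(u)\le2\eta w_0$. By Lemma~\ref{lem:basic}(d), raising $h\ge1$ by one increases $N_h(u)$ by at most $N_h(u)/h\le N_1(u)$. Raising $h$ by a factor of at most $1+\eta$ increases it by at most $\eta w_0$. Therefore $f(1)\le2\eta$, and $f$ rises by at most $2\eta$ between consecutive elements of $H$. Choose $h\in H$ with $h\le h^*$ and
\[
\theta\le f(h)\le\theta+2\eta.
\]

Let $J$ be a child of $I$. By regularity, the noises of its $0$-pieces sum to within $\eta w$ of $f(h)w$. By Lemma~\ref{lem:basic}(b), $N_h(J)$ is at least this sum and exceeds it by at most $hw/w_0\le\eta w$. Thus
\[
(\theta-\eta)w\le N_h(J)\le(\theta+4\eta)w.
\]
Regularity also gives $|0(J)-pw|\le\eta w$. If $J'$ is obtained from $J$ by at most $3\tau\le\eta w$ deletions, then
\begin{align*}
N_h(J')&\ge(\theta-2\eta)w, & 0(J')&\ge(p-2\eta)w,\\
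S_h(J')&\ge(1-\theta-5\eta)w, & 1(J')&\ge(1-p-2\eta)w.
\end{align*}

Set $m=\lfloor(1-10\eta)w\rfloor\ge(1-11\eta)w$. Let $n_0$ be the largest multiple of $\tau$ not exceeding $(p-2\eta)w$, and let $n_1=m-n_0$. Then
\[
(p-3\eta)w\le n_0\le(p-2\eta)w,\qquad (1-p-9\eta)w\le n_1\le(1-p-7\eta)w.
\]
Both numbers are at least $m/3$, and $h\le w_0/(8k)\le m/(4k)$. So $(n_0,n_1,h)$ is a pattern, and its property belongs to $\cQ$. Its thresholds satisfy
\[
\nu\le\theta(1-10\eta)w\le(\theta-2\eta)w,\qquad
\sigma\le(1-\theta)(1-10\eta)w+1\le(1-\theta-5\eta)w.
\]
Hence every $J'$ fits the pattern, and $I$ has the pattern property even after $3\tau$ deletions. Use $I$ as one block. Its value is at least
\[
(\alpha-3\eta)(1-11\eta)kw-\tau\ge(\alpha-11\eta)|I|.
\]

\paragraph{Item 4.}
Prefix sums handle letter counts. For the noise, let $W_h(u)$ be the $2\times2$ matrix whose $(a,b)$ entry is the least cost of a labeling of $u$ with a virtual label $a$ before it and a virtual label $b$ after it. Then $N_h(u)$ is the least entry of $W_h(u)$, and $W_h(uv)$ is the min-plus product of $W_h(u)$ and $W_h(v)$.

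If $h\ge|u|$, each entry is attained with as few changes of label as possible: none if $a=b$, and one otherwise. In that case $W_h(u)$ is obtained from $W_{|u|}(u)$ by adding $h-|u|$ to the off-diagonal entries. So for an aligned dyadic interval of length $2^i$, it suffices to store $W_h$ for $h=2^i$ and for the $O(r(i+1))$ smaller values $h\in H$. Each matrix is computed from the two halves of the interval in constant time. The total time is
\[
\sum_{i\ge0}\frac{\ell}{2^i}\cdot O(r(i+1))=O(r\ell).
\]
Any substring is a concatenation of $O(\log\ell)$ dyadic intervals, so we can test whether it fits a pattern in time $O(\log\ell)$.

By heredity, a string has a pattern property exactly when one can remove a shortest fitting prefix from it $k$ times in succession. With binary search, this test takes time $O(k\log^2\ell)$. The same greedy procedure can be run while reading the string. By Lemma~\ref{lem:walk}, it only needs the number of completed parts, and the letter counts and $K_0,K_1$ for the current part.
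\end{proof}

\section{Linear time algorithm}\label{sec:alg}

\subsection{Parameters and notation conventions}

Let $r=\max(200,\lceil13/\eps\rceil)$. In this section, $x$ and $y$ denote the $r$-stretches of the inputs, and $z$ denotes the $r$-stretch of a longest common subsequence of the inputs. Put $M=\Trivial(x,y)$. Then $z$ is a common subsequence of $x$ and $y$, its runs have length at least $r$, and $M\le|z|\le2M$. Exchanging the strings if necessary, we assume that $1(x)\le1(y)$. Thus $1(x)\le M$, although both strings may be much longer than $M$.

If $M<M_0$, we solve the problem exactly. Shortening each run of zeros in $x$ to length at most $2M$ preserves the LCS and leaves a string of length $O_r(1)$. We test all its subsequences against a table of next occurrences in $y$, in total time $O(|x|+|y|)+O_r(1)$. From now on $M\ge M_0$, and $\tau$ and $\cQ$ are given by Lemma~\ref{lem:struct}.

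Cut $x$ into \emph{cells} after every $\tau$-th one. Each cell has at most $\tau$ ones, and there are at most $M/\tau+1$ cells. The \emph{grid} $G$ consists of the cell boundaries, including $0$ and $|x|$, together with the position of the $(i\tau)$-th zero of each cell, for all $1\le i\le2M/\tau$ for which it exists. Thus $|G|=O((M/\tau)^2)$.

For $Q\in\cQ$, let $\nxt_Q(t)$ be the least $t'\ge t$ such that $y_{(t,t']}$ has $Q$. It is $\infty$ if there is no such $t'$ or if $t=\infty$. For $g\in G$ and multiples $V$ of $\tau$ in $[0,2M]$, define $\DP[0][g]=0$ and, for $V>0$,
\begin{equation}\label{eq:dp}
\DP[V][g]=\min_{g',Q}\ \nxt_Q\big(\DP[V-\val(Q)][g']\big).
\end{equation}
The minimum is over all $g'\le g$ in $G$ and all $Q\in\cQ$ such that $0<\val(Q)\le V$ and $x_{(g',g]}$ has $Q$. An empty minimum is $\infty$. The algorithm fills this table, finds the largest $V^*$ with $\DP[V^*][|x|]<\infty$, and outputs $\lceil V^*/r\rceil$.

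\subsection{Runtime}

Stretching the inputs, finding the grid and preprocessing both strings take time $O(r^2n)$. The table has $(\log n)^{O_r(1)}$ entries, and each is a minimum over $(\log n)^{O_r(1)}$ choices. Heredity lets us compute $\nxt_Q$ by binary search, using the tests in Lemma~\ref{lem:struct}. The total time is
\[
O(r^2n)+(\log n)^{O_r(1)}=O_\eps(n).
\]

\subsection{Correctness}

We first show that restricting the cuts in $x$ to the grid costs little.

\begin{lemma}\label{lem:grid}
For every decomposition $z=z^1\cdots z^P$ into nonempty blocks, there are grid points $0=g_0\le g_1\le\dots\le g_P=|x|$ such that each $x_{(g_{i-1},g_i]}$ contains a subsequence obtained from $z^i$ by at most $3\tau$ deletions.
\end{lemma}
\begin{proof}
Fix an embedding of $z$ in $x$. For each $i<P$, let $C_i$ be the cell containing the last letter of $z^i$, and mark it. In every marked cell, discard the embedded ones and move the embedded zeros, in order, onto the first zeros of the cell. The only marked cells that $z^i$ can meet are $C_{i-1}$ and $C_i$, so it loses at most $2\tau$ ones.

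Let $a_i\le2M$ be the number of zeros of $z^1\cdots z^i$ embedded in $C_i$. Let $g_i$ be the position of zero number $\tau\lfloor a_i/\tau\rfloor$ of that cell, or the left boundary of the cell if $a_i<\tau$. These are nondecreasing grid points. All remaining letters of $z^{i+1}$ lie after $g_i$, and fewer than $\tau$ remaining letters of $z^i$ do. Discarding the latter proves the lemma.
\end{proof}

\begin{lemma}\label{lem:correct}
We have $(\alpha-\eps)|z|\le V^*\le\LCS(x,y)$. A common subsequence of $x$ and $y$ of length $V^*$ can be found in time $O_\eps(n\log n)$.
\end{lemma}
\begin{proof}
Tracing back through \eqref{eq:dp} gives disjoint substrings of $x$ and disjoint substrings of $y$, paired in order. The two members of each pair share a property, and the values of these properties sum to $V^*$. Apply item 2 of Lemma~\ref{lem:struct} to each pair and concatenate the results. This proves the upper bound and the last assertion.

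For the lower bound, take the blocks $z^i$ and properties $Q_i$ from item 3 of Lemma~\ref{lem:struct}, and the grid points $g_i$ from Lemma~\ref{lem:grid}. Fix an embedding of $z$ in $y$. Let $t_i$ be the position of the last letter of $z^i$, with $t_0=0$. By heredity, both $x_{(g_{i-1},g_i]}$ and $y_{(t_{i-1},t_i]}$ have $Q_i$.

Let $V_i=\val(Q_1)+\dots+\val(Q_i)$. Item 2 applied to $u=v=z^i$ gives $\val(Q_i)\le|z^i|$, so $V_i\le2M$. We claim that $\DP[V_i][g_i]\le t_i$ for all $i$. This holds for $i=0$. If $\val(Q_i)>0$, the induction step follows from \eqref{eq:dp} and heredity. If $\val(Q_i)=0$, it follows because $\DP[V][g]$ is nonincreasing in $g$, again by heredity. Hence $V^*\ge V_P\ge(\alpha-13/r)|z|\ge(\alpha-\eps)|z|$.
\end{proof}

\section{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The LCS of the original inputs is $|z|/r$. By Lemma~\ref{lem:correct}, the output $\lceil V^*/r\rceil$ is at least $\alpha-\eps$ times this number. By Lemmas~\ref{lem:correct} and~\ref{lem:stretch}, a common subsequence of the output length exists and can be found in time $O_\eps(n\log n)$. The time to compute the output was bounded in Section~\ref{sec:alg}.
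\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
For item 1, we run the same algorithm, stretching the inputs as they are read. The first pass counts letters. This determines $M$ and which string plays the role of $x$. If $M<M_0$, the second pass stores the shortened string $x$, and the third runs the textbook dynamic program against $y$ one column at a time.

Otherwise, the second pass reads $x$ and recognizes grid points by counting. At each grid point $g'$, it starts one recognizer from item 4 of Lemma~\ref{lem:struct} for every $Q\in\cQ$. This determines all triples $(g',g,Q)$ such that $x_{(g',g]}$ has $Q$.

The third pass reads $y$. Initially the states $(0,g)$ are \emph{reached}. When a state $(V,g')$ is first reached, start a recognizer at the current position for each $Q$ with $0<\val(Q)\le2M-V$. When it accepts, declare $(V+\val(Q),g)$ reached for every $g$ such that $x_{(g',g]}$ has $Q$. By induction on $V$, the state $(V,g)$ is first reached at position $\DP[V][g]$. There are $(\log n)^{O_\eps(1)}$ states and recognizers, each using $O_\eps(\log n)$ bits. Two players can simulate all three passes by exchanging the memory contents.

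For item 2, take the set of strings from Theorem~\ref{thm:bgh}. At an extra cost of $O(\log n)$ bits, we may assume that the transcript determines the output. Suppose distinct members $x,x'$ give the same transcript on the inputs $(x,x)$ and $(x',x')$. Then $(x,x')$ gives that transcript as well. Its output is at least $(\alpha+\eps)n>\LCS(x,x')$, a contradiction. So there are at least $2^{cn}$ transcripts, and the protocol communicates $\Omega_\eps(n)$ bits. The streaming bound follows by simulation.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:q}]
The two most frequent letters of a longest common subsequence make up at least a fraction $2/q$ of it. For each pair of letters, delete all other letters from both inputs and apply Theorem~\ref{thm:main} with accuracy $\eps/2$. Return the largest answer.
\end{proof}

\section{Conclusion and open questions}

Deterministic algorithms reach the ratio $2-\sqrt2-\eps$ in linear time, and those that pass only $o(n)$ bits between the two strings cannot exceed $2-\sqrt2$ by a constant. Several questions remain.

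\begin{itemize}
\item Is there a deterministic truly subquadratic algorithm with a constant ratio above $2-\sqrt2$? By Theorem~\ref{thm:threshold}, it would have to do more than compare short summaries.
\item What is the threshold in Theorem~\ref{thm:threshold} for alphabets of size $q\ge3$? Running our protocol on all pairs of letters shows that it is at least $(4-2\sqrt2)/q$. The $q$-ary codes of \cite{BGH17} show that it is at most $2/(q+\sqrt q)$.
\item Can the common subsequence itself be found in linear time? Can the additive term $(\log n)^{O_\eps(1)}$ be removed, so that the running time is polynomial in $1/\eps$?
\item He and Li \cite{HL23} ask for an almost-linear time constant-factor approximation of $|x|-\LCS(x,y)$. Our methods do not resolve that question.
\end{itemize}

\end{document}
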